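\documentclass[a4paper,10pt]{article}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newcommand{\polylog}{\operatorname{polylog}}
\newcommand{\MinSum}{\operatorname{\mathsf{min-sum}}}
\newcommand{\SlabChoose}{\operatorname{\mathsf{slab-choose}}}
\newcommand{\LCS}{\operatorname{LCS}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\title{Succinct Distance Oracles for Unweighted Planar Graphs\\ and Min-Sum Queries on Persistent Strings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study exact distance oracles that take no more space than the graph itself. We show that every unweighted undirected planar graph with $n$ vertices can be encoded in $O(n)$ \emph{bits}, within $o(n)$ bits of the information-theoretic minimum, so that the distance between any two vertices can be computed in polylogarithmic time. Earlier oracles needed about $\sqrt n$ query time even with $O(n)$ \emph{words}. The same method applies to edit distance. For two strings of length $n$ and any $1\le t\le n$, we report the edit distance between a substring of the first and a substring of the second using $O(n^2/t)$ words and $t^{2+\varepsilon}\polylog n$ time.

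Both results follow from a reduction to a problem on persistent strings of integers: given two versions, find the smallest entry of their sum. We solve this problem in compressed space when the difference between any two choices for the second string is bitonic. The solution is combinatorial and does not use Voronoi diagrams.
\end{abstract}

\section{Introduction}
An \emph{exact distance oracle} for a graph is a data structure that returns the length of a shortest path between two query vertices. For planar graphs there is a long line of work on the trade-off between space and query time~\cite{FR06,Nus11,MS12,CDW17,GMWW18,LP21,C23}. It has reached polylogarithmic query time with $n^{1+o(1)}$ words, where $n$ is the number of vertices.

This progress has not reached the smallest oracles. With $O(n)$ words, the query time has remained at about $\sqrt n$ since the work of Nussbaum~\cite{Nus11} and of Mozes and Sommer~\cite{MS12}. As far as we know, it has been open whether any polynomial improvement is possible in linear space, even for unweighted undirected graphs. For these graphs one can ask for more, since the graph, and therefore its metric, can be described in $O(n)$ bits.

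In this paper we settle the question for unweighted undirected planar graphs. We give an oracle with polylogarithmic query time whose size in bits is optimal up to lower order terms. Our starting point is the representation of persistent strings by Bille and G{\o}rtz~\cite{BG20}. We view the distances from a vertex to a separator as one version of a persistent string, and we answer a distance query by a top-down search over slabs of positions in that string.

\subsection{Distances in Planar Graphs}
All graphs are simple, unweighted, and undirected. We use a word RAM with $\Theta(\log n)$-bit words and measure space in words unless we say otherwise. Our data structures are deterministic, have worst-case query bounds, and can be built in polynomial time. We write $\polylog n$ for $\log^{O(1)} n$. Let $Z_n=\Theta(n)$ be the binary logarithm of the number of unlabeled planar graphs with $n$ vertices.

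\begin{theorem}\label{thm:succinct}
A planar graph with $n$ vertices can be stored in $Z_n+o(n)$ bits so that distance queries take $\polylog n$ time.
\end{theorem}
As usual for succinct graphs, the encoding chooses the numbering of the vertices. An exact oracle determines its graph, so $Z_n-O(1)$ bits are necessary. We derive Theorem~\ref{thm:succinct} from the following trade-off, which works with any numbering.

\begin{theorem}\label{thm:tradeoff}
Let $G$ be a planar graph with $n$ vertices, stored so that the neighbors of a vertex can be listed in constant time each. For every $1\le t\le n$, an additional $O(n/t)$ words suffice to answer distance queries in $(t\log n)^{O(1)}$ time.
\end{theorem}
Thus, for every $\varepsilon>0$, query time $O(n^\varepsilon)$ needs only $n^{1-\Omega(\varepsilon)}$ additional words. For alignment graphs of strings we obtain an explicit dependence on $t$.

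\begin{theorem}\label{thm:edit}
Let $A$ and $B$ be strings of length at most $n$, let $1\le t\le n$, and let $\varepsilon>0$ be a constant. There is a data structure of $O(n^2/t)$ words that, given the endpoints of a substring of $A$ and a substring of $B$, returns their edit distance and the length of their longest common subsequence in $t^{2+\varepsilon}\polylog n$ time.
\end{theorem}
We know of no earlier oracle for this problem with strongly subquadratic space and strongly sublinear query time. In all three theorems the exponent of the logarithm is a large constant, which we have not tried to optimize. In Theorem~\ref{thm:edit} it depends on $\varepsilon$.

\subsection{Min-Sum Queries}\label{sec:definitions}
A \emph{profile} is a string of $k$ integers. We add and subtract profiles entrywise. A \emph{jump} of a string $\varphi$ is an index $j$ with $\varphi[j]\ne\varphi[j+1]$. It lies \emph{inside} an interval if the interval contains both $j$ and $j+1$. We call $\varphi$ \emph{bitonic} if, for every integer $\theta$, the binary string that marks the entries larger than $\theta$ has at most two jumps. A set of profiles is \emph{two-crossing} if the difference of any two of them is bitonic.

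A \emph{version tree} is a rooted tree with a profile at each node. An edge has one \emph{edit} for each jump in the difference of its two profiles. Equivalently, an edit replaces one character in the string of consecutive differences. A \emph{derivation} of \emph{depth} $L$ is a set of version trees arranged in $L$ layers, with the following property. The root profile of each tree is partitioned into intervals, called \emph{pieces}. On each piece it is either constant or equal, up to an additive constant, to the same positions of a profile in an earlier layer. The \emph{size} of a tree is its total number of nodes, edits, and pieces. The \emph{$\delta$-cost} of a derivation is the sum of $s^{1+\delta}$ over the sizes $s$ of its trees.

Given sets of profiles $\cF$ and $\cG$, the \emph{min-sum problem} is to support the following query.
\begin{itemize}
\item $\MinSum(f,g)$: given pointers to $f\in\cF$ and $g\in\cG$, return $\min_j (f[j]+g[j])$.
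\end{itemize}

\begin{theorem}\label{thm:minsum}
Let $\delta>0$ be a constant. Suppose that each of $\cF$ and $\cG$ is contained in a derivation of depth at most $L$ and $\delta$-cost at most $C$, and that $\cG$ is two-crossing. Suppose that $k$, $C$, and the absolute values of all entries are at most $n^{O(1)}$. Then the min-sum problem can be solved with $O(C\log n)$ words and $2^{O(L)}\log^4 n$ query time.
\end{theorem}

\subsection{Techniques}
Bille and G{\o}rtz~\cite{BG20} turn a version tree into a timeline by an Euler tour and build one tree of large degree over the positions of all versions. The children of a node are called slabs, and the node records only the edits that fall in its own slabs. A query translates its time into the local time of the node, selects a slab, and descends. We keep this design but replace their selection by prefix sums with a selection of the slab that contains the minimum of $f+g$.

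We cannot identify that slab, but we can narrow the choice down to two. Fix $f$ and three slabs. We show that if two profiles in $\cG$ rank the three slabs in the same order, then one of them certifies that a slab can be discarded for the other. Every tournament has a dominating set of logarithmic size, so $O(\log n)$ stored profiles provide certificates for all of $\cG$. The search therefore branches by only a constant factor at each node. We choose the degree so large that the slab tree has constant height, which gives constant branching per layer of the derivation.

It remains to find a derivation of depth $O(\log\log n)$ and sublinear cost for the distances to a separator. Adjacent vertices have profiles that differ by at most four edits, so any subtree of the graph is a version tree of linear size. We divide the graph recursively into regions whose sizes grow doubly exponentially from level to level, in such a way that the region boundaries are covered by a few small subtrees. Only the roots of these subtrees have to be assembled from pieces. This saves a polynomial in the region size at each level, and the saving pays for the large degree.

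\subsection{Previous Work}
\paragraph{Planar Distance Oracles}
Fakcharoenphol and Rao~\cite{FR06} obtained $O(n\log n)$ words and $\sqrt n\polylog n$ time. Nussbaum~\cite{Nus11} and Mozes and Sommer~\cite{MS12} obtained $O(n)$ words and $O(n^{1/2+\varepsilon})$ time. Later oracles~\cite{CDW17,GMWW18,LP21,C23} use point location in Voronoi diagrams, following Cabello~\cite{Cab19}. They achieve $n^{1+o(1)}$ words with $\log^{2+o(1)}n$ time, or $n\log^{2+o(1)}n$ words with $n^{o(1)}$ time~\cite{C23}. All of these results allow directed and weighted edges, which ours do not. Narrowing the search to two candidates before recursing is an idea of Long and Pettie~\cite{LP21}, who implement it by different means. Our use of shortest paths as separators follows Thorup~\cite{Tho04}.

\paragraph{Compressed Planar Metrics}
For unweighted graphs, Abboud, Gawrychowski, Mozes, and Weimann~\cite{AGMW18} encode the distances among $m$ terminals in $\sqrt{mn}\polylog n$ bits, with polynomial query time. Li and Parter~\cite{LP19} bound the number of distinct distance patterns to a face. Fredslund-Hansen, Mozes, and Wulff-Nilsen~\cite{FMW21} use such patterns to get constant query time with $O(n^{5/3+\varepsilon})$ words. Closest to our reduction is the work of Mozes, Wallheimer, and Weimann~\cite{MWW22}, who show that the patterns of adjacent vertices differ in a constant number of places and store them persistently along a tree. Their queries involve one pattern, whereas ours combine two.

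\paragraph{Edit Distance Oracles}
Charalampopoulos, Gawrychowski, Mozes, and Weimann~\cite{CGMW21} answer substring queries with $n^{2+o(1)}$ words and $\log^{2+o(1)}n$ time. For longest common subsequences, Sakai~\cite{Sak22} obtains $O(n^2)$ words and $O(\sqrt n)$ time. The known way to use less space is to store Tiskin's compressed distance tables~\cite{Tis} for boxes of side $t$ and search across the boxes. Up to logarithmic factors this takes $n^2/t$ words and $n+t^2$ time; see~\cite{CGMW21}. Theorem~\ref{thm:edit} removes the term $n$ at the price of a factor $t^\varepsilon$.

\subsection{Outline}
Section~\ref{sec:reduction} reduces distance queries to min-sum queries. Section~\ref{sec:slabs} shows how to choose among slabs. Section~\ref{sec:minsum} uses this to prove Theorem~\ref{thm:minsum} and then Theorems~\ref{thm:succinct} and~\ref{thm:tradeoff}. Section~\ref{sec:edit} treats edit distance, and Section~\ref{sec:conclusion} lists open problems.

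\section{Reducing Distance Queries to Min-Sum Queries}\label{sec:reduction}
We first construct a derivation for the distances to a single face and then reduce general queries to this case.

Let $H$ be a connected plane graph with distance function $d$, and let $P$ be a path that runs along the boundary of a face. Let $b_1,\ldots,b_k$ be some of the vertices of $P$, in order. We call them \emph{sites} and identify them with the positions $1,\ldots,k$. The profile of a vertex $u$ is given by $f_u[j]=d(u,b_j)$. The next lemma collects standard consequences of planarity; compare~\cite{LP19,MWW22}.

\begin{lemma}\label{lem:face}
The profiles have the following properties.
\begin{enumerate}[(i)]
\item The set $\{f_u : u\in V(H)\}$ is two-crossing.
\item If $u$ and $v$ are adjacent, then $f_u-f_v$ has at most four jumps.
\item Let $S$ be a union of $z$ intervals of sites, and suppose that every path from $u$ to $S$ meets a vertex set $W$. Then $S$ can be partitioned into $O(z+|W|)$ intervals, on each of which $f_u=f_w+d(u,w)$ for some $w\in W$.
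\end{enumerate}
\end{lemma}
\begin{proof}
(i) Fix $u$, $v$, and $\theta$. Call a vertex $x$ low if $d(u,x)-d(v,x)\le\theta$, and high otherwise. By the triangle inequality, a shortest path from $u$ to a low vertex contains only low vertices, and a shortest path from $v$ to a high vertex contains only high vertices. If four sites alternated between low and high, we would get two disjoint paths joining interleaved pairs of vertices on one face. This is impossible in a plane graph.

(ii) The entries of $f_u-f_v$ lie in $\{-1,0,1\}$. Each jump is therefore a jump for the threshold $-1$ or the threshold $0$, and by (i) each threshold has at most two.

(iii) On $S$ we have $f_u=\min_{w\in W}(f_w+d(u,w))$. Label every site by the vertex $w$ that attains this minimum, breaking ties by a fixed order of $W$. By (i), the labels contain no subsequence $w,w',w,w'$ with $w\ne w'$. After merging equal neighbors they form a Davenport--Schinzel sequence of order two, which has length at most $2|W|-1$. Intersect the runs of equal labels with $S$.
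\end{proof}

\subsection{Dividing the Graph}
We use the $r$-divisions with few holes of Klein, Mozes, and Sommer~\cite{KMS13} in the following form. Let $r$ be at least a suitable constant. A plane triangulation with $N\ge r$ vertices is the union of $O(N/r)$ subgraphs with $O(r)$ vertices each, such that the vertices that a subgraph shares with the others lie on $O(1)$ closed walks (its holes) of total length $O(\sqrt r)$.

An edge added to triangulate a graph may join vertices that are far apart, and then Lemma~\ref{lem:face}(ii) does not apply to it. We therefore triangulate in a way that makes large faces expensive to cross.

\begin{lemma}\label{lem:division}
Let $R$ be a planar graph with $N$ vertices, of which $\mu$ are marked, and let $r$ be at least a suitable constant. Then $R$ is the union of $O(1+(N+\mu\sqrt r)/r)$ subgraphs, called children, with the following properties. Call a vertex shared if it belongs to more than one child.
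\begin{enumerate}[(i)]
\item Each child has $O(r)$ vertices, of which $O(\sqrt r)$ are shared or marked.
\item The shared vertices of each child are covered by $O(r^{1/4})$ subtrees of $R$ with $O(\sqrt r)$ vertices each.
\end{enumerate}
All hidden constants are absolute.
\end{lemma}
\begin{proof}
Attach a path of $\lceil\sqrt r\rceil$ new vertices to every marked vertex. Pack the connected components with at most $r$ vertices greedily into subgraphs with at most $2r$ vertices, all but one of which have at least $r$ vertices. These subgraphs share no vertices.

Embed and triangulate each remaining component separately, as follows. Let $h=\lceil r^{1/4}\rceil$, and consider a face with boundary walk $x_1,\ldots,x_\ell$. Inside it draw a cycle $y_1,\ldots,y_\ell$ and join $y_j$ to $x_j$ and $x_{j+1}$, with cyclic indices.
\begin{itemize}
\item If $\ell\le 3h$, join all $y_j$ to a new center vertex.
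\item If $\ell>3h$, cut the new cycle into $q=\lfloor \ell/h\rfloor$ arcs with between $h$ and $2h$ edges each, and draw $h$ nested rings of $q$ vertices inside it. Join vertex $j$ of the first ring to all vertices of arc $j$. Join vertex $j$ of each later ring to vertices $j$ and $j+1$ of the preceding ring. Join the last ring to a new center vertex, which we call \emph{deep}.
\end{itemize}
This adds $O(\ell)$ vertices to the face and produces a simple triangulation. Take an $r$-division of it with few holes. The children are the subgraphs of these divisions and the packed subgraphs, with all new vertices removed. Their number and sizes are as claimed, and each has $O(\sqrt r)$ shared vertices.

Consider a marked vertex in one of the subgraphs before the removal. Its attached path, including the marked vertex, either lies entirely in the subgraph or contains a vertex that the subgraph shares with another. The paths are disjoint, so each case occurs $O(\sqrt r)$ times. This proves (i).

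For (ii), assign to every vertex a \emph{foot} in $R$. A vertex of $R$ is its own foot, and the foot of a vertex on an attached path is the marked vertex of that path. The vertex $y_j$ has the same foot as $x_j$, vertex $j$ of a ring has the same foot as the first vertex of arc $j$, and a center has the same foot as $x_1$. The feet of two adjacent vertices are at distance at most $3h$ in $R$, unless one of the two is a deep center.

Cut the holes of a subgraph into $O(r^{1/4})$ walks with at most $h$ edges each, and keep those that contain a vertex of $R$. A deep center is more than $h$ edges away from $R$, so the remaining walks avoid deep centers. The feet along such a walk can therefore be connected by a subtree of $R$ with $O(h^2)=O(\sqrt r)$ vertices.
\end{proof}

\subsection{Constructing the Derivation}
Suppose that $H$ has $N$ vertices, of which $m$ are \emph{terminals}. We construct a derivation that contains the profiles of the terminals. Let $r$ be a parameter that is large enough for Lemma~\ref{lem:division}. Put $r_0=r$ and $r_{i+1}=r_i^{9/8}$, and let $K=O(\log\log N)$ be the first index with $r_K\ge N$.

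We define \emph{regions} from the top down. The only region of level $K$ is $H$, and its \emph{boundary} $\partial H$ is empty. To each region $R$ of level $i+1$ we apply Lemma~\ref{lem:division} with parameter $r_i$ and with $\partial R$ marked. The children are regions of level $i$, and the boundary of a child consists of its shared and marked vertices. Induction from the top gives the following facts, where $\lambda=2^{O(K)}=\polylog N$.
\begin{enumerate}[(a)]
\item A region of level $i$ has $O(r_i)$ vertices and $O(\sqrt{r_i})$ boundary vertices. If $i>0$, it has $O(r_i/r_{i-1})$ children. For $i<K$ there are at most $\lambda N/r_i$ regions of level $i$.
\item A vertex of a region $R$ belongs to $\partial R$ if it is incident to an edge of $H$ outside $R$, or if it lies in another region of the same level.
\item The sites in $R$ form at most $|\partial R|+1$ intervals, since by (b) the path $P$ can enter $R$ only at a boundary vertex.
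\end{enumerate}
For a region $R\ne H$, its \emph{cover trees} are the trees given by Lemma~\ref{lem:division}(ii). We root each at a shared vertex of $R$ and drop those that contain none. Each vertex of $\partial R$ that is marked but not shared forms a \emph{singleton tree} of $R$. Such a vertex is a boundary vertex of the parent of $R$ and lies in no sibling of $R$. By (a), level $i$ has
\begin{equation}\label{eq:trees}
O(\lambda N r_i^{-3/4}) \text{ cover trees} \qquad\text{and}\qquad O(\lambda N r_{i+1}^{-1/2})=O(\lambda N r_i^{-9/16}) \text{ singleton trees.}
\end{equation}

An \emph{$R$-profile} of a vertex $x$ is a profile that agrees with $f_x$ on the sites in $R$. We use two operations.
\begin{description}
\item[Spreading] Suppose that we have an $R$-profile $f$ of the root $x$ of a subtree of $H$. Give each vertex $y$ of the subtree the profile $f+f_y-f_x$. This is an $R$-profile of $y$, and it equals $f_y$ if $f=f_x$. By Lemma~\ref{lem:face}(ii) we obtain a version tree with at most four edits per edge.
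\item[Assembling] Let $R$ be a region of level $i>0$, and let $x$ be a vertex that lies on the boundary of every child of $R$ that contains it. Suppose that for every child $R'$, earlier layers contain an $R'$-profile of each vertex of $\partial R'$. By (b), every path from $x$ to a site in $R'$ meets $\partial R'$. By (c) and Lemma~\ref{lem:face}(iii), we can therefore express $f_x$ on the sites in $R'$ with $O(\sqrt{r_{i-1}})$ pieces. Do this for all children, trim overlapping pieces, and fill the gaps with zeros. The result is an $R$-profile of $x$ with $O(r_i/\sqrt{r_{i-1}})=O(r_i^{5/9})$ pieces.
\end{description}
The derivation consists of three groups of layers. If $K=0$, only the last is present.

\paragraph{Local layers}
For $i=0,\ldots,K-1$ we create a layer with an $R$-profile of each vertex of $\partial R$, for all regions $R$ of level $i$. For every cover tree and singleton tree of $R$, we form an $R$-profile of the root and spread it.

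If $i>0$, we assemble the root profile. This is allowed because the root lies in $\partial R$ and is thus marked when $R$ is divided. The version tree has size $O(r_i^{5/9})$. If $i=0$, we use one constant piece for each site in $R$ and zeros in the gaps. The size is then $O(\sqrt r+k_R)$, where $k_R$ is the number of sites in $R$ outside $\partial R$. By (b) the numbers $k_R$ sum to at most $k$, and each region has $O(\sqrt r)$ trees. By~\eqref{eq:trees}, the total size of the layer is therefore
\[
O(\lambda N r_i^{5/9-9/16})=O(\lambda N r_i^{-1/144}),
\]
plus $O(k\sqrt r)$ if $i=0$.

\paragraph{Global layers}
For $i=K-1,\ldots,0$ we create a layer after which $f_w$ is available for every boundary vertex $w$ of level $i$. Let $R$ be a region of level $i$ with parent $R^+$. The profiles of the vertices in $\partial R^+$ are already available, so we only need the cover trees of $R$.

Let $x$ be the root of such a tree. It is a shared vertex, so we can assemble an $R^+$-profile of $x$ from the local layers. Every path from $x$ to a site outside $R^+$ meets $\partial R^+$, so Lemma~\ref{lem:face}(iii) expresses $f_x$ on these sites with $O(\sqrt{r_{i+1}})$ further pieces. Thus $f_x$ has $O(r_{i+1}^{5/9})=O(r_i^{5/8})$ pieces, and we spread it over the tree. By~\eqref{eq:trees}, the total size of the layer is $O(\lambda N r_i^{5/8-3/4})=O(\lambda N r_i^{-1/8})$.

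\paragraph{Terminal layer}
For each terminal $u$, choose a region $R$ of level $0$ that contains it, and create a tree with the single profile $f_u$. We use one constant piece for each site in $R$ and apply Lemma~\ref{lem:face}(iii) with $W=\partial R$ to the other sites. This tree has size $O(r)$.

\medskip
Every tree of level $i$ has size $O(r_i)$, so the $\delta$-cost of its layer exceeds the total size by a factor $O(r_i^\delta)$. For $\delta=1/300$ we have $1/144-\delta\ge\delta$. All entries are $O(N)$ in absolute value. Summing over the $2K+1$ layers proves the next lemma.

\begin{lemma}\label{lem:derivation}
Let $\delta=1/300$. The profiles of the $m$ terminals are contained in a derivation of depth $O(\log\log N)$ and $\delta$-cost $O((m+k)r^2)+N r^{-\delta}\polylog N$.
\end{lemma}

\subsection{From Faces to Graphs}
We will separate the graph by shortest paths. These can be long, so we first show that few of their vertices are needed as sites. For a shortest path $P$ in a connected graph $H$, define
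\[
d_{H,P}(u,v)=\min_{b\in P}\,\bigl(d_H(u,b)+d_H(b,v)\bigr).
\]

\begin{lemma}\label{lem:sites}
If $H$ has $N$ vertices and $m\ge1$ terminals, then there is a set of $O(\sqrt{mN})$ vertices of $P$ that contains a minimizer for $d_{H,P}(u,v)$ for all terminals $u$ and $v$.
\end{lemma}
\begin{proof}
Let the height of a vertex be its distance from the first vertex of $P$, and put $\Lambda=\lceil N/m\rceil$. Choose $a$ so that at most $N/\Lambda\le m$ vertices have height congruent to $a$ modulo $\Lambda$. For an integer $z$, \emph{zone} $z$ consists of the vertices with height in $[a+z\Lambda,\,a+(z+1)\Lambda]$. Its \emph{ports} are its terminals and its vertices at the two extreme heights. If zone $z$ has $q_z$ ports, then $\sum_z q_z\le 4m$.

A zone contains at most $\Lambda+1$ vertices of $P$. If $\Lambda+1\le q_z^2$, we keep all of them. Otherwise, we keep one minimizer for $d_{H,P}(x,y)$ for each pair of ports $x,y$ of the zone, allowing $x=y$. In both cases we keep at most $q_z\sqrt{\Lambda+1}$ vertices, and hence $O(\sqrt{mN})$ in total.

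Let $b$ be a minimizer for terminals $u$ and $v$ that was not kept, and fix a zone containing $b$. A shortest path from $u$ to $b$ contains a port $x$ of this zone, since it either starts in the zone or enters it at an extreme height. Likewise, a shortest path from $v$ to $b$ contains a port $y$. The vertex $b'$ kept for $x,y$ satisfies
\[
d_H(u,b')+d_H(b',v)\le d_H(u,x)+d_{H,P}(x,y)+d_H(y,v)\le d_H(u,b)+d_H(b,v),
\]
so it is also a minimizer for $u$ and $v$.
\end{proof}

\paragraph{One shortest path}
Let $H$ be a connected plane graph with $N\le n$ vertices and $m\ge 1$ terminals. Cut $H$ open along $P$: duplicate the edges and inner vertices of $P$, and give the edges on its left to one copy and those on its right to the other. We obtain a connected plane graph $H'$ with at most $2N$ vertices in which both copies $P^0$ and $P^1$ run along a face. (If $P$ has no inner vertex, take $H'=H$ and $P^0=P^1=P$.) Represent a terminal on $P$ by either of its copies. For a terminal $u$ and a vertex $b\in P$ with copies $b^0$ and $b^1$, we have
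\[
d_H(u,b)=\min\bigl(d_{H'}(u,b^0),\,d_{H'}(u,b^1)\bigr).
\]
Indeed, paths in $H'$ project to walks in $H$. Conversely, some shortest path from $u$ to $b$ follows $P$ after first meeting it, and this path lifts to $H'$.

Use the vertices from Lemma~\ref{lem:sites} as sites, and let $\cF^\sigma$ be the set of terminal profiles in $H'$ with respect to $P^\sigma$. Then $d_{H,P}(u,v)$ is the smallest answer to four min-sum queries, one for each pair $(\cF^\sigma,\cF^{\sigma'})$. By Lemma~\ref{lem:face}(i), Lemma~\ref{lem:derivation}, and Theorem~\ref{thm:minsum}, these queries take $\polylog n$ time, and the space is
\begin{equation}\label{eq:onepath}
\bigl(\sqrt{mN}\,r^2+Nr^{-1/300}\bigr)\polylog n .
\end{equation}

\paragraph{Distances between terminals}
Now let $G$ be a planar graph with $n$ vertices and $m\ge1$ terminals. Every connected planar graph has two shortest paths whose removal leaves components with at most two thirds of the vertices each~\cite{LT79,Tho04}. Starting from the components of $G$, remove such paths recursively. The recursion has depth $O(\log n)$, and the graphs at one depth are disjoint. For each graph $H$ in the recursion that contains a terminal, build the structure above for both of its paths. Each terminal stores a list of the $O(\log n)$ graphs that contain it, with pointers to its profiles.

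For terminals $u$ and $v$, we return the minimum of $d_{H,P}(u,v)$ over all $H$ that contain both and both paths $P$ of $H$, or $\infty$ if there is no such $H$. Each of these values is the length of a walk in $G$. A shortest path from $u$ to $v$ meets a removed path of the last graph $H$ that contains it entirely, so the minimum is $d_G(u,v)$.

By the Cauchy--Schwarz inequality, the sum of~\eqref{eq:onepath} over all $H$ is $(\sqrt{mn}\,r^2+nr^{-1/300})\polylog n$. With $r=\Theta((n/m)^{1/8})$ this is at most
\begin{equation}\label{eq:terminals}
n\,(m/n)^{\alpha}\polylog n, \qquad\text{where } \alpha=1/2400 .
\end{equation}

\paragraph{Distances between all vertices}
Let $\rho=(t\log n)^c$ for a sufficiently large constant $c$. If $\rho>n$, we store nothing and answer queries by breadth-first search. Otherwise, apply Lemma~\ref{lem:division} to $G$ with parameter $\rho$ and no marks, and let the $m=O(n/\sqrt\rho)$ shared vertices be the terminals. We store them in a sorted array together with the structure for their distances. By~\eqref{eq:terminals} and the choice of $c$, this takes $O(n/t)$ words.

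Given $u$ and $v$, run a breadth-first search from each that does not scan the neighbors of terminals. Each search stays in one child. It therefore takes $O(\rho\log n)$ time and reaches $O(\sqrt\rho)$ terminals. Let $d'$ denote the distances found, with $d'=\infty$ for vertices that are not reached. We return the minimum of $d'(u,v)$ and the values
\[
d'(u,w)+d_G(w,w')+d'(v,w')
\]
over terminals $w$ reached from $u$ and $w'$ reached from $v$. A shortest path either contains no terminal or has a first and a last one, so this is $d_G(u,v)$. The time is $\rho\polylog n$. This completes the reduction.

\begin{lemma}\label{lem:reduction}
Theorem~\ref{thm:minsum} implies Theorem~\ref{thm:tradeoff}.
\end{lemma}

\section{Choosing Among Slabs}\label{sec:slabs}
In this section and the next we work under the assumptions of Theorem~\ref{thm:minsum}. Fix a profile $f$ and an interval of positions that is partitioned into $\Delta\le n^{O(1)}$ subintervals, called \emph{slabs}. A \emph{range} is a union of consecutive slabs. We want to support the following query.
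\begin{itemize}
\item $\SlabChoose(Q,g)$: given a range $Q$ and $g\in\cG$, return at most two slabs in $Q$, one of which contains a position minimizing $f+g$ over $Q$.
\end{itemize}
The space should be polynomial in $\Delta$ but only logarithmic in $|\cG|$. We begin with some properties of bitonic strings and with a global structure for comparing profiles.

\begin{lemma}\label{lem:bitonic}
A bitonic string $\varphi$ has the following properties.
\begin{enumerate}[(i)]
\item Among any three disjoint intervals there are two, $X$ and $Y$, with $\max_X\varphi\le\min_Y\varphi$.
\item In any set of disjoint intervals there are at most two on which $\varphi$ is not monotone.
\item Suppose that $\varphi$ has a jump inside $[a,e]$. Then $\varphi$ is nondecreasing on $[a,e]$ if and only if $\varphi[a]<\varphi[e]$ and both the first and the last jump inside $[a,e]$ go up. The symmetric statement holds for nonincreasing.
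\end{enumerate}
\end{lemma}
\begin{proof}
(i) Suppose not. Call the intervals $X$, $Y$, and $Z$, where $X$ has the largest minimum $\theta$. Each of $Y$ and $Z$ contains an entry larger than $\theta$ and an entry that is at most $\theta$. If $X$ also contains an entry larger than $\theta$, the threshold $\theta$ has three jumps, a contradiction.

Otherwise $\varphi=\theta$ on $X$, so each of $Y$ and $Z$ contains a high entry (larger than $\theta$) and a low entry (smaller than $\theta$). From left to right these four entries must read high, low, low, high or low, high, high, low. An entry of $X$ lies before, between, or after the two pairs. It counts as low for the threshold $\theta$ and as high for the threshold $\theta-1$, while the other four keep their labels. One of the two thresholds thus has at least three jumps, again a contradiction.

(ii) Close the string into a cycle, and fix the positions of one maximum and one minimum. They cut the cycle into two arcs. On each arc $\varphi$ is monotone, since otherwise two entries of the arc and the two extremes would alternate around a threshold. Hence $\varphi$ is monotone on every interval that avoids the two positions.

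(iii) The conditions are clearly necessary. Suppose that they hold and that $j$ is the first downward jump inside $[a,e]$. Then $\varphi[j]>\varphi[a]$. Let $c$ minimize $\varphi$ on $[j+1,e]$. We have $\varphi[c]<\varphi[j]$, and $\varphi[c]<\varphi[e]$ because the last jump goes up. The entries at $a<j<c<e$ then alternate around the threshold $\max(\varphi[a],\varphi[c])$, a contradiction.
\end{proof}

\begin{lemma}\label{lem:compare}
The two derivations can be stored in $O(C\log n)$ words so that we can
\begin{enumerate}[(i)]
\item read an entry of a profile, or find a position minimizing it over an interval, in $O(\log n)$ time, and
\item compute the minimum and maximum of $g-p$ over an interval, for $g,p\in\cG$, in $O(\log^2 n)$ time.
\end{enumerate}
\end{lemma}
\begin{proof}
Pad the length to a power of two by repeating the last entry of each profile. This adds no edits or pieces and preserves bitonicity. A \emph{block} is a dyadic interval of positions. The \emph{shape} of a profile on a block is its substring there, with the first entry subtracted from all entries.

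On a block with no edit inside, a profile has the same shape as its parent. On a block within one piece, a root profile is constant or has the shape of a profile in an earlier layer. Each edit and each border between pieces lies inside $O(\log n)$ blocks, so there are $O(C\log n)$ distinct shapes. We store each shape once, with pointers to the shapes of its halves, the first entry of its right half, and the position of a minimum. Each profile stores its first entry and its shape on the whole string. Part (i) follows by descending from that shape.

For (ii), let $\varphi=g-p$. It is constant on a block exactly when $g$ and $p$ have the same shape there, which is a comparison of two pointers. To find the first or last jump of $\varphi$ inside an interval, split the interval into $O(\log n)$ blocks, check the blocks and the borders between them, and descend into at most one block. By Lemma~\ref{lem:bitonic}(iii) we can thus test in $O(\log n)$ time whether $\varphi$ is monotone on an interval. If it is, the extremes are at the endpoints. If not, we halve the interval and recurse. By Lemma~\ref{lem:bitonic}(ii), at most two intervals are halved at each depth.
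\end{proof}

\subsection{Data Structure}
Consider three disjoint intervals. For $g\in\cG$ and one of the intervals $X$, write $\mu_X(g)=\min_X(f+g)$. The \emph{ranking} of $g$ lists the three intervals by nondecreasing $\mu_X(g)$, with ties broken from left to right. For $p,g\in\cG$, we say that $p$ is a \emph{witness} for $g$ if there are intervals $X$ and $Y$, with $X$ before $Y$ in the ranking of $p$, such that
\begin{equation}\label{eq:witness}
\max_X\,(g-p)\le\min_Y\,(g-p).
\end{equation}
In this case $Y$ can be discarded in favor of $X$, whatever the ranking of $g$ is, because
\begin{equation}\label{eq:sound}
\mu_X(g)\le\mu_X(p)+\max_X\,(g-p)\le\mu_Y(p)+\min_Y\,(g-p)\le\mu_Y(g).
\end{equation}

\begin{lemma}\label{lem:witness}
For any three disjoint intervals there is a set of $O(\log n)$ profiles in $\cG$ that contains a witness for every $g\in\cG$.
\end{lemma}
\begin{proof}
Partition $\cG$ into at most six classes by ranking, and let $p$ and $g$ be in the same class. By Lemma~\ref{lem:bitonic}(i), some two intervals $X$ and $Y$ satisfy~\eqref{eq:witness}. If $X$ precedes $Y$ in the common ranking, then $p$ is a witness for $g$. Otherwise $g$ is a witness for $p$, since~\eqref{eq:witness} is equivalent to $\max_Y(p-g)\le\min_X(p-g)$. Every profile is also a witness for itself.

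We now apply the greedy bound for dominating sets in tournaments (see~\cite{MV88}). By averaging, every nonempty subset of a class contains a profile that is a witness for at least half of the subset. Choose such a profile, remove the profiles for which it is a witness, and repeat. The class is exhausted after $O(\log n)$ rounds, since $|\cG|\le C\le n^{O(1)}$.
\end{proof}

For each of the $O(\Delta^6)$ triples of disjoint ranges, we store the set from Lemma~\ref{lem:witness} as a list of pointers, together with the ranking of each member. The lists are kept in a table indexed by the triple, for a total of $O(\Delta^6\log n)$ words. Adding a constant to $f$ changes no ranking, so the same table serves every profile that differs from $f$ by a constant on the union of the slabs.

\subsection{Supporting Queries}
Given $g$ and three disjoint ranges, we scan their list and test~\eqref{eq:witness} by Lemma~\ref{lem:compare}(ii) until we find a witness for $g$. We then discard the range $Y$. This takes $O(\log^3 n)$ time, and by~\eqref{eq:sound} it does not change the minimum of $f+g$ over the union of the ranges.

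To answer $\SlabChoose(Q,g)$, we maintain at most two disjoint ranges whose union contains a minimizer, starting with $Q$ alone. In each round we split every range with more than one slab into two halves. This gives at most four ranges, and we discard ranges as above until at most two remain. After $\lceil\log_2\Delta\rceil$ rounds the ranges are single slabs, and we return them. We have proved the following.

\begin{lemma}\label{lem:slabs}
Given the structure of Lemma~\ref{lem:compare}, a table of $O(\Delta^6\log n)$ words supports $\SlabChoose$ in $O(\log^4 n)$ time. The table is valid for every profile that differs from $f$ by a constant on the union of the slabs.
\end{lemma}

\section{Min-Sum Queries}\label{sec:minsum}
We store the structure of Lemma~\ref{lem:compare} once. In addition, we build the following for each version tree $T$ in the derivation of $\cF$.

Let $s$ be the size of $T$. Cut the positions at every edit of $T$ and at every border between pieces of its root. This gives at most $s$ \emph{elementary intervals}. On an elementary interval, all profiles of $T$ agree up to additive constants. They are therefore all constant there, or they all agree up to constants with one profile in an earlier layer, which we call the \emph{source} of the interval. Build a tree of degree at most $\Delta=\lceil s^{\delta/6}\rceil$ and height at most $D=\lceil 6/\delta\rceil$ whose leaves are the elementary intervals in order. The \emph{span} of a node is the union of the intervals below it, and its slabs are the spans of its children. Each leaf stores a pointer to its source, if it has one.

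As in~\cite{BG20}, we regard an Euler tour of $T$ as a timeline, and each profile stores the time of its first visit. For an internal node $z$, cut the timeline whenever the tour traverses an edge with an edit inside the span of $z$. We call the resulting time intervals the \emph{epochs} of $z$. The profiles visited during one epoch agree up to constants on the span of $z$, so one table from Lemma~\ref{lem:slabs} serves all of them. At $z$ we store the sorted list of epochs and one table for each.

Each edit is traversed twice and lies inside the spans of at most $D$ internal nodes. There are thus $O(Ds)=O(s)$ epochs over all nodes, and their tables take $O(s\Delta^6\log n)=O(s^{1+\delta}\log n)$ words. The sum over all version trees is $O(C\log n)$.

Fix $g\in\cG$. We describe a search that takes a profile $f$ in the derivation of $\cF$ and an interval $Q$, and reports a set of positions containing a minimizer of $f+g$ over $Q$. It starts at the root of the slab tree built for the version tree of $f$. At a node $z$, the interval $Q$ is contained in the span of $z$, and there are two cases.
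\begin{description}
\item[Case 1: Internal node] At most two slabs meet $Q$ without being contained in it. The slabs contained in $Q$ form a range $Q'$. If $Q'$ is not empty, find the epoch of $f$ by binary search and call $\SlabChoose(Q',g)$. For each partially covered slab and each returned slab, continue in the corresponding child with the part of $Q$ in that slab.
\item[Case 2: Leaf] If the leaf has no source, then $f$ is constant on $Q$, and we report a position minimizing $g$ over $Q$ by Lemma~\ref{lem:compare}(i). If it has a source $f'$, then $f+g$ and $f'+g$ have the same minimizers over $Q$, and we start a search for $f'$ and $Q$.
\end{description}
In Case~1, Lemma~\ref{lem:slabs} shows that one of the at most four parts we continue with contains a minimizer over $Q$. Correctness follows by induction. Every new search is in an earlier layer, so a branch of the recursion passes through at most $DL$ internal nodes and $L$ leaves. Hence the recursion has $2^{O(L)}$ steps, each taking $O(\log^4 n)$ time.

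To answer $\MinSum(f,g)$, we search with $Q=[1,k]$, evaluate $f+g$ at the reported positions, and return the smallest value. This proves Theorem~\ref{thm:minsum}, and Theorem~\ref{thm:tradeoff} follows by Lemma~\ref{lem:reduction}.

For Theorem~\ref{thm:succinct} we use the representation of Blelloch and Farzan~\cite{BF10}, which stores an unlabeled planar graph in $Z_n+o(n)$ bits and lists the neighbors of a vertex in constant time each. Apply Theorem~\ref{thm:tradeoff} with $t=\log^2 n$ to the vertex numbering of this representation. This adds $O(n/\log n)$ bits and gives $\polylog n$ query time, as claimed.

Finally, consider the construction time. The divisions and separators can be computed in polynomial time. There are polynomially many profiles of polynomial length, so we can write them out and compute all pieces, shapes, and witness lists directly from their definitions in polynomial time.

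\section{Edit Distance}\label{sec:edit}
We now prove Theorem~\ref{thm:edit}. Let $\LCS(X,Y)$ be the length of a longest common subsequence of $X$ and $Y$. If $X'$ and $Y'$ are obtained by inserting the same new symbol before every character, then the edit distance between $X$ and $Y$ is $|X|+|Y|-\LCS(X',Y')$~\cite{Tis}. It therefore suffices to treat $\LCS$. By padding we may assume that $|A|=|B|=n$ is a power of two.

Let $\Gamma$ be the undirected grid on $\{0,\ldots,n\}^2$ with an extra edge between $(x-1,y-1)$ and $(x,y)$ whenever $A[x]=B[y]$. This graph is planar, and we can list neighbors by reading the strings. Let $u=(i,j)$ and $v=(i',j')$ with $i\le i'$ and $j\le j'$. A shortest \emph{monotone} path from $u$ to $v$, that is, one on which no coordinate decreases, has length
\[
(i'-i)+(j'-j)-\LCS\bigl(A[i+1..i'],\,B[j+1..j']\bigr).
\]
No other path is shorter. To see this, let $\psi(x,y)$ be the monotone distance from $u$ to $(\max(x,i),\max(y,j))$. Appending a character to one string increases $\LCS$ by $0$ or $1$, and appending the same character to both increases it by exactly $1$. Hence $\psi$ changes by at most $1$ along every edge, and $d_\Gamma(u,v)\ge\psi(v)$. It thus suffices to compute $d_\Gamma(u,v)$.

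Fix $0<\delta\le1/6$ with $2/(1-3\delta)\le2+\varepsilon$, and let $b\ge2$ be a power of two with $b=\Theta((t\log^2 n)^{1/(1-3\delta)})$. If $b\ge n$, we store only the strings and answer queries by breadth-first search. Otherwise, the terminals are the vertices with a coordinate divisible by $b$. Consider a dyadic square of side $\eta\ge2b$ and one of its two middle lines. The line splits the square into two closed halves and runs along the outer face of each. We take its vertices as sites and build a min-sum structure in which $\cF$ and $\cG$ are the terminal profiles in the two halves. Both sets are two-crossing by Lemma~\ref{lem:face}(i).

The derivation for a half is as follows. Let $b_i=b^{2^i}$, let $K$ be the last index with $b_K\le\eta/2$, and let $U_i$ be the set of vertices in the half with a coordinate divisible by $b_i$. The first layer is a tree of grid edges spanning $U_K$, whose root profile is written with $\eta+1$ constant pieces. Then, for $i=K-1,\ldots,0$, we add a layer with one tree for each dyadic square of side $b_{i+1}$ in the half. This tree spans the vertices of $U_i$ in the square and is rooted at a corner, whose profile is a single piece from the preceding layer. By Lemma~\ref{lem:face}(ii), the trees for $U_i$ have size $O(b_i^3)$ each and total size $O(\eta^2/b_i)$. The depth is $O(\log\log n)$, and the $\delta$-cost is
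\[
O\Bigl(\sum_i \eta^2\,b_i^{3\delta-1}\Bigr)=O(\eta^2\,b^{3\delta-1}).
\]
There are $O(\log n)$ choices of $\eta$ and $(n/\eta)^2$ squares for each. By Theorem~\ref{thm:minsum}, the total space is $O(n^2b^{3\delta-1}\log^2 n)=O(n^2/t)$. The strings also fit in this bound, since $t\le n$.

For a query, choose dyadic squares of side $b$ that contain $u$ and $v$, and call them their \emph{boxes}. Run a breadth-first search from each of $u$ and $v$ within its box. If the boxes coincide, this gives the answer. Otherwise, they lie in opposite halves of the smallest dyadic square that contains both, for at least one of its middle lines. For every vertex $w$ on the border of the box of $u$ and every vertex $w'$ on the border of the box of $v$, add the two distances found by the searches to the min-sum of the profiles of $w$ and $w'$. We return the smallest of these values.

Each value is the length of a walk from $u$ to $v$. Conversely, a shortest monotone path passes through such a vertex $w$, a vertex of the middle line, and such a vertex $w'$, in this order and possibly with some of them equal. A monotone path stays inside every rectangle that contains its endpoints, so the four subpaths lie in the respective boxes and halves. The answer is therefore $d_\Gamma(u,v)$. We perform $O(b^2)$ min-sum queries, which take $t^{2+\varepsilon}\polylog n$ time in total. This proves Theorem~\ref{thm:edit}.

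\section{Conclusion and Open Problems}\label{sec:conclusion}
Exact distances in an unweighted undirected planar graph can be reported in polylogarithmic time with only $o(n)$ bits beyond an optimal encoding of the graph. The exponent of the logarithm is large, and it would be interesting to make it small, for instance by a search that does not branch. We have also made no attempt at a near-linear construction time. Finally, Lemma~\ref{lem:face}(ii) fails for general edge lengths, and we leave open whether weighted planar graphs admit an oracle with $O(n)$ words and $n^{1/2-\Omega(1)}$ query time.

\end{document}
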